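\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Large Deviations for the Range on Groups]{Large Deviations and a Collapse Transition for the Range of Random Walks on Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large deviation principle for the range of finite-range random walks on every finitely generated group of at least cubic growth. On non-amenable groups we determine the phase diagram of the walk weighted by the exponential of its range. There is exactly one phase transition, and it is of first order. Below it the range is sublinear; at and above it the walk has positive speed. Above it, moreover, the free energy is real-analytic and the range satisfies a central limit theorem.
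\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group with identity $e$, let $S=S^{-1}$ be a finite generating set with word metric $d$, and let $\mu$ be a probability measure with support $S$. The measure $\mu$ need not be symmetric. Consider the random walk $(X_n)_{n\geq0}$ with step distribution $\mu$ started at $e$, and its range $\bR_n=|\{X_0,\dots,X_n\}|$. Put
$$
p_n=\P[X_n=e],\qquad G(z)=\sum_{n\ge0}p_nz^n,\qquad \rho=\limsup_{n\to\infty}p_n^{1/n}.
$$
Throughout we assume that $\Gamma$ has at least cubic growth; equivalently, it is not virtually $\Z^k$ with $k\le2$. Then the walk is transient, and $\bR_n/n$ converges almost surely to $\fr=1/G(1)$; see Guivarc'h \cite{Gu}. We ask how unlikely the other values of $\bR_n/n$ are, and what the walk looks like when it is pushed towards them. For $\beta\in\mathbb{R}$ let
$$
Z_n(\beta)=\E\bigl[e^{\beta(\bR_n-1)}\bigr],\qquad \Lambda(\beta)=\lim_{n\to\infty}\frac1n\log Z_n(\beta),
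$$
and let $\P_n^\beta$ be the law of the first $n$ steps, reweighted by $e^{\beta(\bR_n-1)}/Z_n(\beta)$. For $\beta<0$ this is the annealed law of a walk that survives among independent traps.On $\Z^k$ much is known. Jain and Pruitt \cite{JP} proved the central limit theorem, and Hamana and Kesten \cite{HK} treated upper deviations. Lower deviations of centred walks have sub-exponential cost; see Donsker and Varadhan \cite{DV}, van den Berg, Bolthausen and den Hollander \cite{BBH}, and Asselah and Schapira \cite{AS}. For self-attracting walks with a drift, Ioffe and Velenik \cite{IV1,IV2} described the ballistic phase and the critical point. On free products of graphs, Gilch \cite{Gi} proved existence and analyticity of the asymptotic range and a central limit theorem; see also Gilch and Oppelmayer \cite{GO}. In the present notation those results concern $\beta=0$. Sznitman \cite{Sz} studied traps on hyperbolic space, and Benjamini, Izkovsky and Kesten \cite{BIK} studied the range of bridges on groups. For $\beta>0$ the closest result is due to Hutchcroft \cite{Hu}. He proved positive speed and purely exponential growth for repulsive walks on graphs with a transitive non-unimodular group of automorphisms. To our knowledge, no large deviation principle for the range was available on general groups.

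Our first result provides one.

\begin{Th}\label{thm:ldp}
The sequence $\bR_n/n$ satisfies a large deviation principle with speed $n$ and rate function $I(x)=\sup_\beta\,(\beta x-\Lambda(\beta))$. This function is finite and continuous on $[0,1]$, with
$$
I(0)=-\log\rho,\qquad I(1)=-\lim_{n\to\infty}\frac1n\log\P[\bR_n=n+1].
$$
If $\rho=1$, then $I$ vanishes on $[0,\fr]$. If $\rho<1$, then there is $x_c\in(0,\fr)$ such that $I$ is affine on $[0,x_c]$ and real-analytic with $I''>0$ on $(x_c,\fr]$. If $\Gamma$ is non-amenable, then $I$ is real-analytic with $I''>0$ on all of $(x_c,1)$.
\end{Th}

Recall that $\rho<1$ whenever $\Gamma$ is non-amenable. The affine piece of $I$ comes from a first-order phase transition, which is the subject of the second result.

\begin{Th}\label{thm:transition}
Assume $\rho<1$. There is $\beta_c\in(-\infty,0)$ such that $\Lambda(\beta)=\log\rho$ if and only if $\beta\le\beta_c$, and
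$$
x_c=\Lambda'(\beta_c+)\geq\frac1{G(1/\rho)}>0 .
$$
For $\beta<\beta_c$ we have $\bR_n/n\to0$ in $\P_n^\beta$-probability. If $\Gamma$ is non-amenable, then $\rho^{-n}Z_n(\beta_c)$ has a positive finite limit, and $\P_n^{\beta_c}[d(e,X_n)\ge\eps n]\to1$ for some $\eps>0$.
\end{Th}

The third result shows that on non-amenable groups there is no further transition. Note that $Z_n$ is a polynomial in $e^\beta$ and the step probabilities, so it is defined for all $\tau=(\beta',\mu')\in\mathbb{C}\times\mathbb{C}^S$.

\begin{Th}\label{thm:extended}
Let $\Gamma$ be non-amenable and $\beta>\beta_c$.
\begin{enumerate}
\item[(i)] On a complex neighbourhood of $(\beta,\mu)$ there are holomorphic functions $\mathsf A\ne0$ and $\Lambda$ such that, uniformly and for some $c>0$,
\begin{equation}\label{equ:regular}
Z_n(\tau)=\mathsf A(\tau)\,e^{n\Lambda(\tau)}\bigl(1+O(e^{-cn})\bigr).
\end{equation}
\item[(ii)] We have $\Lambda''(\beta)>0$, and under $\P_n^\beta$
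$$
\frac{\bR_n-n\Lambda'(\beta)}{\sqrt n}\xrightarrow{\mathcal D}N\bigl(0,\Lambda''(\beta)\bigr).
$$
\item[(iii)] There is $\eps>0$ with $\P_n^\beta[d(e,X_n)\le\eps n]=O(e^{-\eps n})$.
\end{enumerate}
\end{Th}

Thus, on every non-amenable group, the weighted walk has positive speed if and only if $\beta\geq\beta_c$. No hyperbolicity, cut sets or smallness of $\rho$ is required.

For $\beta\le0$ we use a renewal structure of Ornstein--Zernike type, in the spirit of \cite{IV1,IV2}, and all estimates come from deleting loops. On $\Z^k$ with drift this part recovers known phenomena. For $\beta>0$ the main step is to show that the law of the endpoint has exponentially small $\ell^2$-operator norm. Such spectral estimates were used for self-avoiding walk by Nachmias and Peres \cite{NP} when $\rho$ is small, and an $\ell^2$-gap for percolation on all non-amenable quasi-transitive graphs was recently announced in \cite{OA}. We use neither result. Our argument repeatedly lowers the cost of a random path that connects two pieces of the walk. The idea of joining pieces by short connecting paths goes back to \cite{HK}, and our expansions over overlapping intervals are modelled on Brydges and Spencer \cite{BS}.

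The paper is organized as follows. Section \ref{sec:prelim} contains notation and tools. Section \ref{sec:attractive} treats $\beta\le0$ and proves Theorem \ref{thm:transition}. In Section \ref{sec:gap} we establish the spectral estimate for $\beta>0$, from which Theorem \ref{thm:extended} is derived in Section \ref{sec:analyticity}. Theorem \ref{thm:ldp} is proved in Section \ref{sec:ldp}, and Section \ref{sec:remarks} collects some remarks.

\section{Random Walks on Groups and Their Range}\label{sec:prelim}

\subsection{Words and Weights}

A word $u=s_1\dots s_n$ over $S$ has length $|u|=n$, positions $x_t=s_1\cdots s_t\in\Gamma$ and endpoint $\bar u=x_n$. It is a \emph{loop} if $\bar u=e$. A \emph{factor} is a subword of consecutive letters. Put
$$
p(u)=\prod_i\mu(s_i),\qquad \cR(u)=\{x_0,\dots,x_n\},\qquad r(u)=|\cR(u)|-1 .
$$
Then $J(u,v):=r(u)+r(v)-r(uv)=|\cR(u)\cap\bar u\cR(v)|-1\geq0$. More generally, let $v_1,\dots,v_k$ be factors of $u$ in disjoint places, and let $A_i\subseteq\cR(u)$ be the set visited along $v_i$. Then
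\begin{equation}\label{equ:loss}
\sum_ir(v_i)-r(u)\le\sum_{i<j}|A_i\cap A_j| .
\end{equation}

The sequence $Z_n(\beta)=\sum_{|u|=n}p(u)e^{\beta r(u)}$ is submultiplicative for $\beta\ge0$ and supermultiplicative for $\beta\le0$. Hence $\Lambda$ exists. It is convex, non-decreasing and $1$-Lipschitz, and $\Lambda(0)=0$. Jensen's inequality gives $\Lambda(\beta)\ge\beta\fr$. A concatenation of loops of length $m$ stays in a fixed ball, so $\Lambda\ge\frac1m\log p_m$ for all $m$. Therefore $\Lambda\geq\log\rho$. Set
$$
\beta_c=\inf\{\beta:\Lambda(\beta)>\log\rho\}.
$$
Then $\beta_c=0$ if $\rho=1$, and $\beta_c<0$ otherwise.

For fixed $\beta$ we use the normalized weights
$$
W(u)=p(u)e^{\beta r(u)-\Lambda(\beta)|u|},\qquad b_n=\sum_{|u|=n}W(u).
$$
They satisfy $W(uv)=W(u)W(v)e^{-\beta J(u,v)}$. We have $b_n\le1$ for $\beta\le0$ and $b_n\ge1$ for $\beta\ge0$. For a set $F$ of words, let $K_F(g)$ be the sum of $W(u)$ over all $u\in F$ with $\bar u=g$. We write $K_n$ if $F=S^n$.

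\subsection{Convolution Estimates}

For $f:\Gamma\to[0,\infty)$, let $\|f\|$ be the norm of convolution by $f$ on $\ell^2(\Gamma)$. This norm is monotone and submultiplicative, and $\sup f\le\|f\|\le\sum f$. We abbreviate $\|F\|=\|K_F\|$. The following facts are classical.
\begin{enumerate}
\item[(F1)] We have $p_n\le\rho^n$, and $G(1/\rho)<\infty$ because the growth is more than quadratic (Guivarc'h; see \cite[Theorem 7.8]{Wo}).
\item[(F2)] If $\Gamma$ is non-amenable, then $\rho\le\theta:=\|\mu\|<1$. This is Kesten's theorem \cite{Ke}, applied to the symmetric measure $\mu*\check\mu$, whose support generates a subgroup of index at most $2$. Here $\check\mu(g)=\mu(g^{-1})$.
\item[(F3)] Any convolution of probability measures in which $n$ factors equal $\mu$ is bounded by $Cn^{-3/2}$.
\end{enumerate}
For (F3), cubic growth gives the Nash inequality $\|f\|_2^2-\|f*\mu\|_2^2\ge c\|f\|_2^{10/3}$ for probability measures $f$; see \cite[Chapter VI]{VSC}. The other factors do not increase the $\ell^2$-norm. So each half of the product has $\ell^2$-norm $O(n^{-3/4})$, and the Cauchy--Schwarz inequality applies.

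For a random word $V$, let $T_V$ be the law of $\bar V$. Let $O_V^+(g)$ and $O^-_V(g)$ be the probabilities that $g$ is the product of a prefix, respectively a suffix, of $V$. If $|V|\le m$, then $\|O_V^\pm\|\le m+1$. For independent $V,Y,V'$, the sets visited along $V$ and along $V'$ in the word $VYV'$ have an intersection of expected size at most
\begin{equation}\label{equ:meet}
(O_V^-*T_Y*O_{V'}^+)(e)\le\|O_V^-\|\,\|T_Y\|\,\|O^+_{V'}\| .
\end{equation}

\subsection{Generating Functions}

The implicit function theorem and the residue theorem give the following standard lemma.

\begin{Lemma}\label{lem:pole}
Let $N(z,\tau)$ and $D(z,\tau)$ be holomorphic near $\{|z|\le\varrho\}\times\{\tau_0\}$. Suppose that $D(\cdot,\tau_0)$ has exactly one zero $z_0$ in this disc, that it is simple, that $0<|z_0|<\varrho$, and that $N(z_0,\tau_0)\ne0$. Then, uniformly near $\tau_0$, the $n$-th Taylor coefficient of $N/D$ equals $\mathsf A(\tau)z(\tau)^{-n}(1+O(e^{-cn}))$, where $\mathsf A\neq0$ and $z(\cdot)$ are holomorphic.
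\end{Lemma}

Call $\beta$ \emph{regular} if (\ref{equ:regular}) holds near $(\beta,\mu)$. For $0<z<e^{-\Lambda(\beta)}$, let $\bE_z$ denote expectation for a random word $u$ whose law is proportional to $z^{|u|}p(u)e^{\beta r(u)}$. This law is a mixture of the $\P_n^\beta$. If $\beta$ is regular, the mixing weights escape to infinity as $z\uparrow e^{-\Lambda(\beta)}$.

\begin{Lemma}\label{lem:regular}
Let $\beta$ be regular. Under $\P_n^\beta$ the range has mean $n\Lambda'(\beta)+O(1)$ and variance $n\Lambda''(\beta)+O(1)$, and it satisfies the central limit theorem of Theorem \ref{thm:extended}(ii). If $\Lambda'(\beta)>0$, then $\Lambda''(\beta)>0$.
\end{Lemma}

\begin{proof}
For the moments, differentiate the logarithm of (\ref{equ:regular}) and use Cauchy's estimates. For the limit theorem, expand $Z_n(\beta+it/\sqrt n)/Z_n(\beta)$.

Suppose that $x=\Lambda'(\beta)>0$ and $\Lambda''(\beta)=0$. Then $\bE_z[(r(u)-x|u|)^2]$ is bounded in $z$. Split $u$ into \emph{runs}, that is, maximal factors in which each letter is the inverse of the preceding one. There are at least $r(u)$ runs. Lengthening a run by two letters changes neither $\cR(u)$ nor the other runs. Condition on the word obtained by shortening each run, two letters at a time, to length $1$ or $2$. Then $r(u)$ is fixed, and the numbers of removed pairs are independent geometric variables with parameters $z^2\mu(s)\mu(s^{-1})$. Hence $\bE_z[(r(u)-x|u|)^2]\ge cz^2\,\bE_z[r(u)]$. The right-hand side tends to infinity as $z\uparrow e^{-\Lambda(\beta)}$, a contradiction.
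\end{proof}

We also use the following covering fact. Every finite family of intervals has a subfamily with disjoint interiors whose total length is at least half the length of the union. To see this, take every second interval of a minimal subcover.

\section{The Attractive Regime}\label{sec:attractive}

In this section $\rho<1$ and $\beta\le0$. The basic observation is that deleting a loop from a word does not increase its range, and so does not decrease $e^{\beta r}$.

\subsection{Renewal Structure}

An \emph{excursion} of $u$ is an interval $[s,t]$ with $s<t$ such that $s$ and $t$ are consecutive visits to the same point. There are $|u|-r(u)$ excursions. With $\sigma=e^{-\beta}-1\ge0$ we get
$$
e^{\beta r(u)}=e^{\beta|u|}\sum_F\sigma^{|F|},
$$
where $F$ runs over all sets of excursions. An integer $0<t<|u|$ is a \emph{cut} of $F$ if it is not interior to any member of $F$. Whether $[s,t]$ is an excursion depends only on the letters in that interval. Splitting at the cuts therefore gives
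\begin{equation}\label{equ:renewal}
\sum_{n\ge0}Z_n(\beta)z^n=\frac1{1-\Pi(z)},\qquad \Pi(z)=\sum_{n\ge1}\Pi_n(\beta)z^n,
\end{equation}
where
$$
\Pi_n(\beta)=e^{\beta n}\sum_{|u|=n}p(u)\sum_{F\text{ without cuts}}\sigma^{|F|}.
$$
Given $u$, the set $F$ can be sampled by keeping each excursion independently with probability $1-e^\beta$.

\begin{Lemma}\label{lem:massgap}
Uniformly for $\beta$ in compact subsets of $(\beta_c,0]$, we have $\Pi_n(\beta)\le Ce^{(\Lambda(\beta)-c)n}$ for some $c>0$.
\end{Lemma}

\begin{proof}
Call an excursion \emph{long} if its length exceeds $M$. Suppose first that the long excursions of $u$ cover at least half of $[0,n]$. Then at most $n/M$ of them, with disjoint interiors, have total length $m\geq n/4$. There are $O(e^{\eps_Mn})$ choices for these intervals, where $\eps_M\to0$ as $M\to\infty$. Delete the corresponding loops. By (F1) and $Z_{n-m}\le e^{(n-m)\Lambda}$, such words contribute at most
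$$
Ce^{\eps_Mn}\,(\rho e^{-\Lambda})^{n/4}\,e^{n\Lambda}
$$
to $Z_n$. As $\rho e^{-\Lambda}<1$, this is of the required form once $M$ is fixed large enough.

For every other word, at least $n/2-1$ integers in $(0,n)$ are not interior to a long excursion. Choose $(n/2-1)/M$ or more of them at mutual distance at least $M$. Each is interior to at most $M$ excursions, and no excursion has two of them in its interior. So they are cuts independently, each with probability at least $e^{\beta M}$. These words contribute at most $(1-e^{\beta M})^{(n/2-1)/M}Z_n$ to $\Pi_n$.
\end{proof}

\begin{Prop}\label{prop:attractive}
Every $\beta\in(\beta_c,0]$ is regular. If $\Gamma$ is non-amenable, then $\|K_n\|$ decays exponentially.
\end{Prop}

\begin{proof}
Take $\beta_1\in(\beta_c,\beta)$ close to $\beta$. For $\tau=(\beta',\mu')$ close enough to $(\beta,\mu)$ we have $|e^{-\beta'}-1|\le e^{-\beta_1}-1$, and so $|\Pi_n(\tau)|\le e^{3(\beta-\beta_1)n}\Pi_n(\beta_1)$. By Lemma \ref{lem:massgap}, $\Pi$ is holomorphic in $(z,\tau)$ for $z$ in a disc of radius larger than $z_0=e^{-\Lambda(\beta)}$. At $(\beta,\mu)$ the coefficients are non-negative and the series (\ref{equ:renewal}) has radius of convergence $z_0$. Hence $\Pi(z_0)=1$. Since $\Pi_1>0$, this zero of $1-\Pi$ is simple and is the only one in $|z|\le z_0$. Lemma \ref{lem:pole} yields regularity.

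Let $\widehat\Pi_n(g)$ be the part of $\Pi_nz_0^n$ that comes from words with $\bar u=g$. Then $\widehat\Pi=\sum_n\widehat\Pi_n$ is a probability measure that dominates $z_0e^\beta\mu$. By (F2),
\begin{equation}\label{equ:blocknorm}
\|\widehat\Pi\|\le1-z_0e^\beta(1-\theta)<1 .
\end{equation}
By Lemma \ref{lem:massgap}, $\|\sum_n\zeta^n\widehat\Pi_n\|<1$ for some $\zeta>1$. Thus $\sum_n\zeta^nK_n=\sum_j(\sum_n\zeta^n\widehat\Pi_n)^{*j}$ has finite norm.
\end{proof}

\subsection{The Jump of the Range}

A word $u$ with a marked factor $y$ that is a loop corresponds bijectively to a loop $y$ together with a word $u'$ and a marked time $s\in[0,|u'|]$. The weights in $\bE_z$ are related by
\begin{equation}\label{equ:delete}
\text{weight}(u)=\text{weight}(u')\cdot z^{|y|}p(y)\,e^{\beta|\cR(y)\setminus A|},\qquad A=x_s^{-1}\cR(u').
\end{equation}
The last factor is at most $1$.

\begin{Prop}\label{prop:jump}
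For $\beta\in(\beta_c,0]$ we have $\Lambda'(\beta)\ge1/G(1/\rho)$.
\end{Prop}

\begin{proof}
Given $u$ and a time $t$, let $s$ be the first visit to $x_t$, and delete the loop between $s$ and $t$. Then $s$ is one of the $r(u')+1$ times at which $u'$ visits a new point. By (\ref{equ:delete}),
$$
\bE_z[|u|+1]\le G(z)\,\bE_z[r(u)+1].
$$
Let $z\uparrow e^{-\Lambda(\beta)}<1/\rho$ and apply Lemma \ref{lem:regular}.
\end{proof}

In particular $\beta_c>-\infty$, because $\Lambda$ is bounded from below.

\subsection{The Critical Point}

\begin{Prop}\label{prop:critical}
If $\Gamma$ is non-amenable, then $m(\beta)=\sum_nn\,\Pi_n(\beta)e^{-n\Lambda(\beta)}$ is bounded on $(\beta_c,\beta_c/2]$.
\end{Prop}

\begin{proof}
Put $\mathcal L=\bE_z[|u|+1]$. The constants below depend neither on $\beta$ nor on $z$.

\emph{Step 1.} Call a time $t$ \emph{deep} if the ball of radius $k$ around $x_t$ lies in $\cR(u)$. By non-amenability, at most $(1+\iota)^{-k}(|u|+1)$ points have this property, for some $\iota>0$. The total weight $\sum_y\rho^{-|y|}p(y)$ of the first-return loops is $U=1-1/G(1/\rho)<1$. Deleting the last $l$ excursions from $x_t$ before time $t$ shows that, on average, at most $U^l\mathcal L$ times are preceded by $l$ or more visits to the same point. The expected number of deep times is therefore at most $(U^l+l(1+\iota)^{-k})\mathcal L$. Fix $l$ and then $k$ so that this is at most $\mathcal L/16$.

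Call an excursion $[s,t]$ deep if at least half of the times in $(s,t]$ are deep. By the covering fact, the deep excursions cover an expected length of at most $\mathcal L/4$.

\emph{Step 2.} Fix a set $A\subset\Gamma$. For a path $y_0=e,y_1,\dots$, call $j$ \emph{exposed} if some point within distance $k$ of $y_j$ lies outside $A\cup\{y_0,\dots,y_j\}$. We claim that there is $\gamma<1$, independent of $A$, such that the loops $y$ of length $m$ with more than $m/2$ exposed times in $(0,m]$ satisfy
\begin{equation}\label{equ:exposed}
\sum_y\rho^{-m}p(y)e^{\beta|\cR(y)\setminus A|}\le k\,\gamma^{m/(2k)-1}.
\end{equation}
The function $h(g)=\sum_n\rho^{-n}\P[gX_n=e]$ is positive and finite by (F1), and $\sum_s\mu(s)h(gs)\le\rho h(g)$. So the numbers $\mu(s)h(gs)/(\rho h(g))$ are the transition probabilities of a killed Markov chain. They are at least $a=\min_s\mu(s)^2$, and the chain follows a loop $y$ with probability $\rho^{-|y|}p(y)$.

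After an exposed time, the chain visits a new point outside $A$ within $k$ steps with probability at least $a^k$. The factor that these $k$ steps contribute to $e^{\beta|\cR(y)\setminus A|}$ therefore has conditional expectation at most $\gamma=1-a^k(1-e^{\beta_c/2})$. Fix a residue class modulo $k$, and let $N$ count the exposed times $j\le m-k$ in it. Successive conditioning gives $\E[e^{\beta|\cR(y)\setminus A|}\gamma^{-N};\text{ not killed}]\le1$. Every loop in (\ref{equ:exposed}) has $N\ge m/(2k)-1$ for some class, which proves the claim.

\emph{Step 3.} An excursion that is not deep gives, in (\ref{equ:delete}), a loop as in (\ref{equ:exposed}). So for large $M$, the non-deep excursions longer than $M$ cover an expected length of at most $\mathcal L\sum_{m>M}mk\gamma^{m/(2k)-1}\le\mathcal L/4$. Together with Step 1, on average at least $\mathcal L/2-1$ times in $(0,|u|]$ are not interior to an excursion longer than $M$. Each of them ends a piece of the decomposition (\ref{equ:renewal}) with probability at least $e^{\beta_cM}$.

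The expected number of pieces is $\Pi(z)/(1-\Pi(z))$, and $\bE_z|u|=z\Pi'(z)/(1-\Pi(z))$. Letting $z\uparrow e^{-\Lambda(\beta)}$ gives $m(\beta)\le2e^{-\beta_cM}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}]
The assertions on $\Lambda$ follow from the definition of $\beta_c$ and Proposition \ref{prop:jump}. For $\beta<\beta_c$,
$$
\P_n^\beta[\bR_n-1\ge\eps n]\le e^{-(\beta_c-\beta)\eps n}Z_n(\beta_c)/Z_n(\beta)=e^{-(\beta_c-\beta)\eps n+o(n)}.
$$

Let $\Gamma$ be non-amenable. By Proposition \ref{prop:critical}, the probability laws $(\Pi_n(\beta)e^{-n\Lambda(\beta)})_n$ are tight as $\beta\downarrow\beta_c$. Their limit $(\Pi_n(\beta_c)\rho^{-n})_n$ is an aperiodic probability law with finite mean $\bar m$. By the renewal theorem, $b_n=\rho^{-n}Z_n(\beta_c)\to1/\bar m$.

Now split $K_n$ according to the number $j$ of pieces. The part with $j\le n/(2\bar m)$ has mass $o(1)$ by the law of large numbers. The remainder has norm at most $\sum_{j>n/(2\bar m)}\|\widehat\Pi\|^j$, which is exponentially small because (\ref{equ:blocknorm}) also holds at $\beta_c$. A ball of radius $\eps n$ has at most $(|S|+1)^{\eps n}$ points. So its $K_n$-mass tends to zero if $\eps$ is small.
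\end{proof}

\section{A Spectral Gap in the Repulsive Regime}\label{sec:gap}

In this section and the next, $\Gamma$ is non-amenable and $\beta>0$. Thus $\Lambda=\Lambda(\beta)\geq0$ and $W(uv)\le W(u)W(v)$.

\begin{Prop}\label{prop:gap}
The norms $\|K_n\|$ decay exponentially.
\end{Prop}

If this failed, there would be many words whose endpoints are badly spread out. We show that inserting such words into a connecting path lowers its cost by a fixed amount. This cannot be repeated indefinitely.

\subsection{Preparations}

\begin{Lemma}\label{lem:poly}
There is $a\geq1$ with $b_m\le(m+2)^a$ for all $m$.
\end{Lemma}

\begin{proof}
Concatenate $k$ independent words with law $\P_m^\beta$, each followed by $t$ steps of the random walk. By (\ref{equ:meet}), the right-hand side of (\ref{equ:loss}) for these $k$ words has mean at most $k(m+1)^2\theta^t/(1-\theta^t)$. This is at most $k$ for a suitable $t=O(\log(m+2))$. Jensen's inequality gives $Z_{k(m+t)}\ge Z_m^ke^{-\beta k}$. Letting $k\to\infty$ we obtain $b_m\le e^{\beta+t\Lambda}$.
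\end{proof}

In particular, $B(\ell):=\sum_{m\le\ell}b_m\le(\ell+2)^{a+1}$.

Let $Q:\Gamma\to[0,\infty)$ satisfy $\|Q\|\le C_0$. A point $g$ of a finite set $A$ is \emph{sparse in $A$} if $\sum_{x\in A}Q(g^{-1}x)\le2C_0$. Since $\sum_{g,x\in A}Q(g^{-1}x)\le C_0|A|$, at least half of the points of $A$ are sparse. A non-empty word $v$ is \emph{good} if both $e$ and $\bar v$ are sparse in $\cR(v)$.

\begin{Lemma}\label{lem:good}
Suppose that $\|K_m\|\geq1$ for all $m$. Then for all large $\ell$, uniformly in $Q$, the set $\mathcal G$ of good words of length at most $\ell$ satisfies $\|\mathcal G\|\ge\sqrt\ell-1$.
\end{Lemma}

\begin{proof}
Choose $\delta>0$ with $\theta e^{2\beta\delta}<1$. The words $u\in S^m$ with $r(u)\le2\delta m$ have norm at most $(\theta e^{2\beta\delta})^m$. For large $m$, the remaining words thus have norm at least $1/2$. Each of them has at least $\delta m$ \emph{sparse times}, meaning times $t$ such that $x_t$ is sparse in $\cR(u)$. The factor between two sparse times is good.

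Put $q=\ell^{-1/2}$ and $\xi=(1+q)^{-\delta/2}<1$. Let $H=\sum_m\xi^mK_m$, which is summable, and let $H_0$ be the part of $H$ that comes from good words. Expand $(1+q)^{\#\text{sparse times}}$ as a sum over sets of sparse times, and cut the word at those times. Submultiplicativity gives, pointwise on $\Gamma$,
$$
\sum_u\xi^{|u|}(1+q)^{\#\text{sparse times}}\,W(u)\,\mathbf 1_{\{\bar u\}}\le H+\sum_{j\ge0}q^{j+1}\,H*H_0^{*j}*H .
$$
The left-hand side has norm at least $\frac12(1+q)^{\delta m/2}$ for all large $m$, so its norm is infinite. Hence $\|H_0\|\ge1/q=\sqrt\ell$. By Lemma \ref{lem:poly}, $\sum_{m>\ell}\xi^mb_m\le1$ for large $\ell$.
\end{proof}

\subsection{Lowering the Cost of a Connection}

Call $\alpha\in\mathbb R$ \emph{attainable} if there is $D<\infty$ such that, for arbitrarily large real $n$, there is a random word $V$ with law $\kappa$ satisfying
\begin{equation}\label{equ:attainable}
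|V|\le Dn,\qquad \|T_V\|\le e^{-n},\qquad \kappa(u)\le e^{\alpha n}W(u)\quad\text{for all }u .
\end{equation}
The random walk itself shows that $\Lambda/\log(1/\theta)$ is attainable. Every attainable $\alpha$ is non-negative, since $1\le e^{\alpha n}B(Dn)$.

\begin{Lemma}\label{lem:improve}
Suppose that $\|K_m\|\geq1$ for all $m$. If $\alpha$ is attainable, then so is $\alpha-1/(4a+7)$.
\end{Lemma}

\begin{proof}
Take $V$ as in (\ref{equ:attainable}) with $n$ large.

\emph{Step 1: links.} Let $\mathcal C$ be the set of words with $|u|\le Dn$ and $\kappa(u)\ge W(u)/(2B(Dn))$. Then $\kappa(\mathcal C)\ge1/2$ and
\begin{equation}\label{equ:Cnorm}
\|\mathcal C\|\le2B(Dn)e^{-n}.
\end{equation}
A \emph{link} is a random word $L=YV'Y'$ with independent parts. Here $V'$ has law $\kappa(\cdot\,|\,\mathcal C)$, and $Y,Y'$ each consist of $t=\lceil\sqrt n\rceil$ steps of the random walk. Its length is at most $N=\lceil Dn\rceil+2t$, and $\|T_L\|\le2e^{-n}$. Since $r(L)\ge r(V')$, we have
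\begin{equation}\label{equ:linkcost}
\P[L=u]\le2e^{\alpha n+2\Lambda t}W(u).
\end{equation}
Moreover, for large $n$,
$$
\|O_L^\pm\|\le\frac1{1-\theta}+\theta^t(N+1)\le\frac{C_0}2,\qquad C_0:=\frac4{1-\theta}.
$$

\emph{Step 2: pieces.} Apply Lemma \ref{lem:good} with $Q(g)=O_L^+(g)+O_L^-(g^{-1})$ and $\ell=e^{n/(2a+3)}$. The words of length at most $\ell$ with a factor in $\mathcal C$ have norm at most $B(\ell)^2\|\mathcal C\|$. By (\ref{equ:Cnorm}) this tends to zero as $n\to\infty$. Let $\mathcal P$ be the set of good words of length at most $\ell$ with no factor in $\mathcal C$. Its total weight satisfies
$$
W(\mathcal P)\ge\|\mathcal P\|\ge\sqrt\ell/2 .
$$
A \emph{piece} is a random word with law $W/W(\mathcal P)$ on $\mathcal P$.

\emph{Step 3: chains.} Let $\Xi=V_1L_1\dots V_kL_k$ be made of independent pieces $V_i$ and links $L_i$. Put $\mathcal J=\sum_i(r(V_i)+r(L_i))-r(\Xi)\geq0$. We bound $\E\mathcal J$ by (\ref{equ:loss}) and (\ref{equ:meet}).
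\begin{itemize}
\item A piece and an adjacent link contribute at most $2C_0$, because the piece is good.
\item Two consecutive links contribute at most $C_0^2$.
\item Every other pair is separated by $j\ge1$ links and contributes at most $(\ell+1)^2(2e^{-n})^j$. There are at most $4k$ such pairs for each $j$.
\end{itemize}
Since $\ell^2e^{-n}\to0$, we get $\E\mathcal J\le C_1k$ with $C_1=4C_0+C_0^2+1$.

Let $\kappa'$ be the law of $\Xi$ conditioned on $\mathcal J\le2C_1k$, an event of probability at least $1/2$. Under $\kappa'$ the length is at most $k(\ell+N)$. The law of the endpoint has norm at most $2(2e^{-n})^k\le e^{-n'}$, where $n'=k(n-\log4)$.

\emph{Step 4: cost.} Fix one decomposition of a word $u$ into $k$ pieces and $k$ links, and consider any other. Each link of the second decomposition has a factor in $\mathcal C$, so it does not lie inside a piece of the first. It therefore overlaps a link of the first, and it starts in one of at most $2Nk$ positions. So $u$ has at most $\binom{2Nk}kN^k\le(6N^2)^k$ decompositions.

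For each decomposition, $\prod_iW(V_i)W(L_i)=e^{\beta\mathcal J}W(u)$. With (\ref{equ:linkcost}) we obtain
\begin{align*}
\kappa'(u)&\le2\Bigl(24N^2\,\ell^{-1/2}\,e^{\alpha n+2\Lambda t+2\beta C_1}\Bigr)^kW(u)\\
&=\exp\Bigl(n'\bigl(\alpha-\tfrac1{4a+6}+o(1)\bigr)\Bigr)W(u),
\end{align*}
where $o(1)\to0$ as $n\to\infty$, uniformly in $k\ge1$. Fix $n$ large and let $k$ be arbitrary. Then (\ref{equ:attainable}) holds for $\kappa'$ and $n'$, with $\alpha-1/(4a+7)$ in place of $\alpha$ and $(\ell+N)/(n-\log4)$ in place of $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Since $\|K_m\|$ is submultiplicative, it either decays exponentially or is at least $1$ for all $m$. In the second case, finitely many applications of Lemma \ref{lem:improve} produce a negative attainable number. This is impossible.
\end{proof}

\section{Analyticity in the Repulsive Regime}\label{sec:analyticity}

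Let $V_M$ be a random word with law $\P_M^\beta$. By Proposition \ref{prop:gap}, $C_2:=\sum_i\|K_i\|$ is finite and $\eta_M:=\|K_M\|$ tends to zero. Note that $\|T_{V_M}\|\le\eta_M$. By submultiplicativity, the product of the first $i$ letters of $V_M$ has law at most $K_i\,b_{M-i}/b_M$. The same holds for the last $i$ letters.

\begin{Lemma}\label{lem:bounded}
We have $b^*:=\sup_Mb_M<\infty$. Consequently $\|O^\pm_{V_M}\|\le C_3:=b^*C_2$ for all $M$.
\end{Lemma}

\begin{proof}
Suppose that $b_M=\max_{m\le M}b_m$ and $\eta_M\le1/2$. Then $\|O^\pm_{V_M}\|\le C_2$. For a concatenation of $k$ independent copies of $V_M$, the right-hand side of (\ref{equ:loss}) has mean at most $2C_2^2k$. Jensen's inequality gives $b_{kM}\ge b_M^ke^{-2\beta C_2^2k}$, and $k\to\infty$ yields $b_M\le e^{2\beta C_2^2}$. Hence $(b_M)$ is bounded.
\end{proof}

\subsection{Expansion into Clusters}

For $\tau=(\beta',\mu')$ let $W_\tau$ be the weight $W$ formed with $\beta'$ and $\mu'$, but still normalized by $e^{-\Lambda(\beta)|u|}$. Put $b_n(\tau)=e^{-n\Lambda(\beta)}Z_n(\tau)$. We cut a word of length $NM+j$, where $0\le j<M$, into blocks $v_0,\dots,v_{N-1}$ of length $M$ and a block $v_N$ of length $j$.

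For $1\le k\le i$, the integer $J_i^k=J(v_{i-k}\dots v_{i-1},v_i)$ lies in $[0,M]$ and is non-decreasing in $k$. Put
$$
g_i^1=e^{-\beta'J_i^1},\qquad g_i^k=e^{-\beta'J_i^k}-e^{-\beta'J_i^{k-1}}\quad(k\ge2).
$$
Then
\begin{equation}\label{equ:telescope}
W_\tau(v_0\dots v_N)=\prod_{i=0}^NW_\tau(v_i)\prod_{i=1}^N\sum_{k=1}^ig_i^k .
\end{equation}
For $k\ge2$, $g_i^k$ vanishes unless the blocks $v_{i-k}$ and $v_i$ visit a common point. We restrict $\tau$ to a neighbourhood of $(\beta,\mu)$, depending on $M$, in which $\sum_k|g_i^k|\le3$ and $|W_\tau(v)|\le2W(v)$ for $|v|\le M$.

Expanding the last product in (\ref{equ:telescope}) selects one interval $[i-k_i,i]$ for each $i$. We split at the indices that are not interior to any of these intervals. A cluster of length $L$ between two consecutive such indices contributes
$$
E_L(v_0,v_L)=\sum_{v_1,\dots,v_{L-1}}\ \prod_{i=1}^{L-1}W_\tau(v_i)\ \sideset{}{^*}\sum_{k_1,\dots,k_L}\ \prod_{i=1}^Lg_i^{k_i}.
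$$
The starred sum is over all choices $k_i\le i$ for which each of $1,\dots,L-1$ is interior to some interval. In particular $E_1=e^{-\beta'J}$.

Realize $V_M$ on a probability space $(\Omega,\nu)$, and put $w_\tau=b_MW_\tau(V_M)/W(V_M)$. Let $\mathcal E_L$ be the operator on $L^2(\nu)$ with kernel $E_L(V_M(\omega),V_M(\omega'))\,w_\tau(\omega')$. Let
$$
\phi_{j,L}(\omega)=\sum_{|v|=j}E_L(V_M(\omega),v)W_\tau(v).
$$
Write $\mathcal E(\zeta)=\sum_{L\ge1}\zeta^L\mathcal E_L$ and $\phi_j(\zeta)=\sum_{L\ge1}\zeta^L\phi_{j,L}$. The expansion reads
\begin{equation}\label{equ:resolvent}
\sum_{N\ge1}b_{NM+j}(\tau)\,\zeta^N=\int w_\tau\cdot\bigl(\mathrm{Id}-\mathcal E(\zeta)\bigr)^{-1}\phi_j(\zeta)\,d\nu .
\end{equation}
Note that $\phi_0(\zeta)$ is the constant function $\zeta$.

\begin{Lemma}\label{lem:cluster}
There is $C$ such that, for all large $M$ and all $L\ge2$, the norms of $\mathcal E_L$ and $\phi_{j,L}$ are at most $C^L\eta_M^{(L-1)/6}$.
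\end{Lemma}

\begin{proof}
Let $v_0,\dots,v_L$ be independent with the laws $\P^\beta_{|v_i|}$. Let $\mathcal A$ be the event that each of $1,\dots,L-1$ lies strictly between the indices of two blocks that visit a common point. Then
$$
|E_L(v_0,v_L)|\le(6b^*)^L\,\P[\mathcal A\mid v_0,v_L].
$$
So both norms are at most $2b^*(6b^*)^L\,\P[\mathcal A]^{1/2}$; for $\mathcal E_L$ we use the Hilbert--Schmidt norm.

On $\mathcal A$, choose a minimal family of such pairs $s_h<t_h$, ordered by $s_h$. Minimality gives $t_h\le s_{h+2}<s_{h+3}$. Hence one residue class of $h$ modulo $3$ yields disjoint intervals $[s_h,t_h]$ with $\sum(t_h-s_h-1)\ge(L-1)/3$. There are at most $2^{L+1}$ families of disjoint intervals, and disjoint intervals give independent events. By (\ref{equ:meet}), blocks $s$ and $t\geq s+2$ meet with probability at most $C_3^2\eta_M^{t-s-1}\le(C_3^2\eta_M)^{t-s-1}$. Therefore $\P[\mathcal A]\le2^{L+1}(C_3^2\eta_M)^{(L-1)/3}$ for large $M$.
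\end{proof}

\subsection{The Leading Pole}

\begin{Prop}\label{prop:repulsive}
Every $\beta>0$ is regular.
\end{Prop}

\begin{proof}
We first work at $\tau=(\beta,\mu)$. Take any sequence $M\to\infty$. Along a subsequence, $b_M$ converges to some $b_\infty\geq1$, and for each $k$ the joint law of the first $k$ and last $k$ letters of $V_M$ converges. By Skorokhod's theorem we may realize all $V_M$ on one space $(\Omega,\nu)$ so that, for each $k$, these letters are almost surely eventually constant.

Consider two independent copies of $V_M$. The last $i$ letters of the first, followed by the first $i'$ letters of the second, form a loop with probability at most $(b^*)^2\|K_i\|\|K_{i'}\|$. This bound is summable and does not depend on $M$. Hence $J(V_M(\omega),V_M(\omega'))$ converges in probability to a finite limit $J_\infty(\omega,\omega')$. So $\mathcal E_1$ converges in Hilbert--Schmidt norm to the operator $\mathcal Q$ with kernel $b_\infty e^{-\beta J_\infty}$. By Lemma \ref{lem:cluster}, $\mathcal E(\zeta)\to\zeta\mathcal Q$ locally uniformly in $\zeta\in\mathbb C$.

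The operator $\mathcal Q$ is compact and its kernel is positive almost everywhere. By Jentzsch's theorem \cite[Theorem V.6.6]{Sch}, its spectral radius $\lambda>0$ is an algebraically simple eigenvalue, and the rest of the spectrum has strictly smaller modulus. The corresponding eigenfunctions $h$ of $\mathcal Q$ and $h^*$ of its adjoint are positive; normalize them by $\langle h^*,h\rangle=1$. Put $\mathcal Hf=\langle h^*,f\rangle h$. Choose $\varrho>1/\lambda$ such that $\mathrm{Id}-\zeta(\mathcal Q-\lambda\mathcal H)$ is invertible for $|\zeta|\le\varrho$.

For large $M$, the operator $\mathcal B=\mathrm{Id}-\mathcal E(\zeta)+\zeta\lambda\mathcal H$ is invertible on this disc as well, and
$$
\bigl(\mathrm{Id}-\mathcal E(\zeta)\bigr)^{-1}=\mathcal B^{-1}+\frac{\zeta\lambda\,\mathcal B^{-1}\mathcal H\mathcal B^{-1}}{D(\zeta)},\qquad D(\zeta)=1-\zeta\lambda\langle h^*,\mathcal B^{-1}h\rangle .
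$$
As $M\to\infty$, $D(\zeta)\to1-\zeta\lambda$ uniformly. By Rouch\'e's theorem, $D$ has exactly one zero $\zeta_0$ in the disc, it is simple, and $\zeta_0\to1/\lambda$. Thus (\ref{equ:resolvent}) has the form $N_j/D$, with $N_j$ and $D$ holomorphic in $\zeta$ and in $\tau$ near $(\beta,\mu)$. Moreover,
$$
N_0(\zeta_0)\to b_\infty\lambda^{-1}\langle1,h\rangle\langle h^*,1\rangle>0 .
$$
So for $j=0$ the point $\zeta_0$ is a pole. Since $1\le b_n\le b^*$, Pringsheim's theorem gives $\zeta_0=1$, and the same bounds give $N_j(1)\ne0$ for every $j$.

Lemma \ref{lem:pole} now yields (\ref{equ:regular}), except that the amplitude $\mathsf A$ may depend on $n$ modulo $M$. The initial sequence was arbitrary, so this holds for all large $M$. Apply it to $M$ and to $M+1$. The two functions $\Lambda(\tau)$ have the same real part $\lim\frac1n\log|Z_n(\tau)|$ and agree at $(\beta,\mu)$, so they coincide. The amplitude then has the periods $M$ and $M+1$, and so it does not depend on $n$.
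\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extended}]
Part (i) follows from Propositions \ref{prop:attractive} and \ref{prop:repulsive}. By Proposition \ref{prop:jump} and convexity, $\Lambda'>0$ on $(\beta_c,\infty)$, so (ii) follows from Lemma \ref{lem:regular}. Finally,
$$
\P_n^\beta[d(e,X_n)\le\eps n]\le(|S|+1)^{\eps n}\,\|K_n\|/b_n .
$$
Since $b_n$ has a positive limit, (iii) follows from Propositions \ref{prop:attractive} and \ref{prop:gap}.
\end{proof}

\section{The Large Deviation Principle}\label{sec:ldp}

Here $\Gamma$ is again any group of at least cubic growth. If $\rho=1$, put $x_c=\fr$.

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
\emph{The rate function.} We have $I(0)=-\inf\Lambda=-\log\rho$. The function $\beta-\Lambda(\beta)$ is non-decreasing, so submultiplicativity gives
$$
-I(1)=\inf_{\beta\ge0}\inf_n\frac1n\log\E\bigl[e^{-\beta(n+1-\bR_n)}\bigr]=\inf_n\frac1n\log\P[\bR_n=n+1].
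$$
The last infimum is a limit, and it is finite because $\Gamma$ has geodesics of every length. Being convex and lower semicontinuous, $I$ is finite and continuous on $[0,1]$. It is infinite outside this interval.

The subdifferential of $\Lambda$ at $\beta_c$ contains $[0,x_c]$. Hence
\begin{equation}\label{equ:affine}
I(x)=\beta_cx-\log\rho\qquad\text{for }0\le x\le x_c .
\end{equation}
If $\rho<1$, then Propositions \ref{prop:attractive} and \ref{prop:jump} and Lemma \ref{lem:regular} show that $\Lambda$ is analytic with $\Lambda''>0$ on $(\beta_c,0]$, and that $\Lambda'(0)=\fr$. In the non-amenable case, Theorem \ref{thm:extended} extends this to $(\beta_c,\infty)$, and $\Lambda'(\beta)\to1$ as $\beta\to\infty$ since $I(1)<\infty$. The claims on analyticity and strict convexity of $I$ follow from the inverse function theorem.

\emph{The bounds.} The upper bound is the general one of the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}. For the lower bound it suffices, by continuity of $I$, to show for $x\in(0,1)$ and $\eps>0$ that
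\begin{equation}\label{equ:lower}
\liminf_{n\to\infty}\frac1n\log\P\bigl[|\bR_n/n-x|<\eps\bigr]\ge-I(x).
\end{equation}

If $x_c<x\le\fr$, write $x=\Lambda'(\beta)$. By Lemma \ref{lem:regular}, $\bR_n/n\to x$ under $\P_n^\beta$. Undoing the reweighting gives (\ref{equ:lower}).

Let $\fr<x<1$. For large $m$ there is $\beta_m>0$ such that $r$ has mean $xm$ under $\P_m^{\beta_m}$. Concatenate $k$ independent words $V_i$ with this law, each followed by $t=\lceil m^{3/4}\rceil$ steps of the random walk. The density of the resulting law with respect to $\P$ is $\prod_ie^{\beta_mr(V_i)}/Z_m(\beta_m)$. By the law of large numbers and $Z_m(\beta_m)\geq e^{m\Lambda(\beta_m)}$, it is at most $e^{kmI(x)+o(k)}$ with probability tending to $1$ as $k\to\infty$. By (F3), the right-hand side of (\ref{equ:loss}) has mean at most
$$
k\sum_{j\ge1}(m+1)^2\,C(jt)^{-3/2}=k\cdot O(m^{7/8}).
$$
The inserted steps add at most $kt$ points. So if $m$ is large, the range divided by $k(m+t)$ is within $\eps/2$ of $x$ with probability at least $1/2$, for all large $k$. This gives (\ref{equ:lower}), since $I(x)\geq0$ and adding fewer than $m+t$ further steps changes the range by a bounded amount.

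Finally let $0<x\le x_c$. Take $x'\in(x_c,1)$ and put $s=x/x'$. Let the walk perform loops of even length $m$ during the first $(1-s)n+O(1)$ steps, and let it visit about $x'sn$ points during the remaining steps. The first part stays in a fixed ball. By the cases already treated, the left-hand side of (\ref{equ:lower}) is at least
$$
\frac{1-s}m\log p_m-sI(x').
$$
Let $m\to\infty$ and $x'\downarrow x_c$. By (\ref{equ:affine}), the limit is $-I(x)$.
\end{proof}

\section{Remarks}\label{sec:remarks}

On $(\beta_c,0]$ we have $1/G(1/\rho)\le\Lambda'\le1/G(1)$. Integrating locates the critical point:
$$
G(1/\rho)\log\rho\le\beta_c\le G(1)\log\rho .
$$
For simple random walk on the free product of three or more copies of $\Z/2\Z$ one has $G(1/\rho)=2G(1)$. There the density of the range jumps from $0$ to at least half of its typical value $\fr$.

For symmetric $\mu$, Theorem \ref{thm:ldp} and Kesten's criterion show that lower deviations of the range have exponential cost exactly when $\Gamma$ is non-amenable. For simple random walk, $|S|e^{-I(1)}$ is the connective constant of the Cayley graph.

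Three matters are not settled here. We do not know whether $\Lambda$ is analytic on $(0,\infty)$ for amenable groups. At $\beta=\beta_c$ the range is of linear order by Theorem \ref{thm:transition}, but we have not shown that $\bR_n/n$ tends to $x_c$. Lastly, our results cover all non-amenable free products of finitely generated groups, but not the inhomogeneous free products of graphs considered in \cite{Gi}, since the proofs rely on translation invariance.

\end{document}
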